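\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rmrk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Dd}{D_{\rm dry}}
\newcommand{\Dw}{D_{\rm wet}}
\newcommand{\dist}{\operatorname{dist}}

\title{Cusp solutions of vector Allen-Cahn equations with three wells and the line tension at wetting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the planar minimizers of a three-well vector Allen-Cahn energy when the triangle inequality between the wells is an equality, assuming only that minimizing heteroclinics are unique. Besides the one-dimensional solutions there is a new one: a triple junction of angle zero, in which the middle phase fills a channel of generically logarithmic width. It exists exactly when the two outer wells are joined by a minimizing heteroclinic.

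We then prove that the line tension of a triple junction has a finite limit as its angle $\theta$ closes. The limit is zero at a continuous wetting transition and positive at a first-order one, where it is generically approached according to the $\theta\log\theta$ law predicted by Indekeu.
\end{abstract}

\section{Introduction}

Entire minimizing solutions $u:\R^2\to\R^m$ of the vector Allen-Cahn system
\[
\Delta u=\nabla W(u)
\]
are the local models for the way phases meet. When $W$ has three wells whose distances $d_{ij}$, defined in \eqref{dist} below, satisfy the strict triangle inequality, there is a solution shaped like a triple junction. For $m=2$ it was constructed with symmetry in \cite{BGS} and without it in \cite{AG,SS}, and it is studied further in \cite{G1,G2}. If instead $d_{13}=d_{12}+d_{23}$, the second phase is said to wet the interface between the other two. Bronsard, Sandier and Sternberg \cite{BSS} showed that all minimizers are then one-dimensional, under generic assumptions and provided no minimizing heteroclinic joins the first well directly to the third. This leaves open what becomes of the junction when its angle closes. We answer that question, both for the solution and for its energy.

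We begin with the hypotheses. The potential $W\in C^3(\R^m;[0,\infty))$ satisfies
\begin{equation}\label{wells}
\{W=0\}=P=\{p_1,p_2,p_3\},\quad D^2W(p_i)>0,\quad p\cdot\nabla W(p)\ge0\ \text{ for }|p|\ge M.
\end{equation}
We write $e(u)=\frac12|\nabla u|^2+W(u)$ and $E(u,\Omega)=\int_\Omega e(u)$, in one or two variables. A \emph{minimizer} is a bounded map $u:\R^2\to\R^m$ that minimizes $E$ under compactly supported perturbations. We set
\begin{equation}\label{dist}
d(p,q)=\inf\Big\{\int_0^1\sqrt{2W(\gamma)}\,|\gamma'|:\ \gamma(0)=p,\ \gamma(1)=q\Big\},\qquad d_{ij}=d(p_i,p_j).
\end{equation}
A \emph{connection} $\zeta_{ij}:\R\to\R^m$ is a map going from $p_i$ to $p_j$ with $E(\zeta_{ij},\R)=d_{ij}$, normalized by $\int x\,e(\zeta_{ij})\,dx=0$. We assume that
\begin{equation}\label{unique}
\text{two distinct wells are joined by at most one connection,}
\end{equation}
and we are concerned with the case
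\begin{equation}\label{deg}
d_{13}=d_{12}+d_{23}.
\end{equation}
Then $\zeta_{12}$ and $\zeta_{23}$ exist, while $\zeta_{13}$ may or may not. Let
\[
Z_{a,b}(x)=\zeta_{12}(x-a)+\zeta_{23}(x-b)-p_2,\qquad H_{ij}=p_i\mathbf 1_{\{x<0\}}+p_j\mathbf 1_{\{x>0\}}.
\]

\begin{defn}
A \emph{cusp solution} is a minimizer $u(x,y)$ such that $u(R\,\cdot)\to H_{13}$ in $L^1_{\rm loc}$ as $R\to\infty$ and, for some functions $x_0,a,b$ of $y$,
\begin{align*}
&\|u(\cdot,y)-\zeta_{13}(\cdot-x_0(y))\|_{H^1(\R)}\to0&&\text{as }y\to-\infty,\\
&\|u(\cdot,y)-Z_{a(y),b(y)}\|_{H^1(\R)}\to0,\quad b(y)-a(y)\to+\infty&&\text{as }y\to+\infty.
\end{align*}
\end{defn}

\begin{thm}\label{class}
Assume \eqref{wells}, \eqref{unique} and \eqref{deg}. Up to a rigid motion of the plane, every nonconstant minimizer is either a connection $\zeta_{ij}(x)$ or a cusp solution. Cusp solutions exist if and only if $\zeta_{13}$ exists, and they all have the same excess energy
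\[
\tau_*=\lim_{R\to\infty}\big(E(u,\R\times(-R,R))-2Rd_{13}\big)\in(0,\infty).
\]
\end{thm}

When $\zeta_{13}$ does not exist, this is the theorem of \cite{BSS} without its assumptions on the linearized equations and on the Hessians at the wells. When $\zeta_{13}$ exists, the conclusion of that theorem fails. So does the statement, proved in \cite[Theorem 1.3]{SS} under the strict inequality, that a minimizer with a flat blowdown is one-dimensional. Combined with the known existence result, Theorem~\ref{class} gives a criterion that does not mention the triangle inequality.

\begin{cor}\label{iff}
Let $m=2$ and assume \eqref{wells} and \eqref{unique}. A minimizer whose range has all three wells in its closure exists if and only if each pair of wells is joined by a connection.
\end{cor}

For sharp asymptotics we need two generic conditions. The first comes from \cite{Sch}:
\begin{equation}\label{nondeg}
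\text{for each connection }\zeta,\text{ the kernel of }-\pt_x^2+D^2W(\zeta)\text{ in }H^1(\R)\text{ is }\R\zeta'.
\end{equation}
Let $\mu^2$ be the smallest eigenvalue of $D^2W(p_2)$, with $\mu>0$. The limits
\[
v_1=\lim_{x\to+\infty}e^{\mu x}(\zeta_{12}(x)-p_2),\qquad v_3=\lim_{x\to-\infty}e^{-\mu x}(\zeta_{23}(x)-p_2)
\]
always exist. The second condition, which follows from the hypotheses of \cite{BSS}, is
\begin{equation}\label{generic}
v_1\cdot v_3\ne0.
\end{equation}

\begin{thm}\label{shape}
Assume in addition \eqref{nondeg} and \eqref{generic}, and let $u$ be a cusp solution. As $y\to-\infty$, $u(\cdot,y)$ converges exponentially to a fixed translate of $\zeta_{13}$. As $y\to+\infty$,
\[
a(y)=-\frac{2d_{23}}{\mu\,d_{13}}\log y+O(1),\qquad b(y)=\frac{2d_{12}}{\mu\,d_{13}}\log y+O(1).
\]
\end{thm}

We turn to the energy of junctions with a small angle. Suppose that a potential satisfies the strict triangle inequalities, and fix a connection for each pair of wells. Three rays with unit directions $t_{ij}$ such that $\sum d_{ij}t_{ij}=0$ divide the plane into three phases. The bisectors of the phases bound three sectors, each containing one ray. Let $\mathcal C$ be the class of Lipschitz maps $w:\R^2\to\R^m$ that differ in each sector, together with their gradient, by $O(e^{-c|z|})$ from a translate of the connection laid along the ray. Here $c>0$ may depend on $w$. The \emph{line tension} \cite[Chapter 8]{RW} is
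\[
\tau(W)=\inf_{w\in\mathcal C}\tau(w),\qquad \tau(w)=\lim_{R\to\infty}\big(E(w,B_R)-R(d_{12}+d_{23}+d_{13})\big).
\]

Now let $W$ satisfy \eqref{wells}, \eqref{unique} and \eqref{deg}. Let $W_n$ satisfy \eqref{wells}, with the same $M$, as well as the strict triangle inequalities, and suppose that
\[
\e_n=\|W_n-W\|_{C^3(B_{2M})}\to0 .
\]
The angle $\theta_n$ of the second phase then tends to $0$. Along a subsequence, the connections $\zeta^n_{13}$ of $W_n$ either converge to $\zeta_{13}$ or split into two layers that move infinitely far apart (Lemma~\ref{compact}). The wetting transition is called \emph{first-order} in the former case and \emph{continuous} in the latter.

\begin{thm}\label{tension}
\begin{itemize}
\item[(i)] At a continuous transition, $\tau(W_n)\to0$.
\item[(ii)] At a first-order transition, $\tau(W_n)\to\tau_*>0$.
\item[(iii)] If the transition is first-order, $W$ satisfies \eqref{nondeg} and \eqref{generic}, and $\e_n\le C\theta_n^2$, then
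\[
\tau(W_n)=\tau_*-\frac{2\,d_{12}d_{23}}{\mu\,d_{13}}\;\theta_n\log\frac1{\theta_n}+O(\theta_n).
\]
\end{itemize}
\end{thm}

The condition $\e_n\le C\theta_n^2$ holds for any smooth one-parameter family of potentials along which $d_{12}+d_{23}-d_{13}$ vanishes with nonzero one-sided derivative. Remark~\ref{example} exhibits potentials satisfying all the hypotheses.

The behavior of the line tension at wetting has a long history in physics, where both a vanishing limit \cite{WC} and a divergence \cite{VR} were proposed. Indekeu \cite{In1,In2} used a model that retains only the thickness of the wetting film. For short-range forces he predicted the two limits above, the $\theta\log\theta$ term and the logarithmic profile. Numerical studies of the full system are in \cite{SW,KW}. We know of no earlier proof for the partial differential equation. We do not determine the rate in (i), nor whether the cusp solution is unique.

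Our proofs regard $u$ as a curve $y\mapsto u(\cdot,y)$ of one-dimensional profiles. This idea goes back to \cite{ABG,Sch} and is put in metric form in \cite{MS}. Here one end of the curve lies at infinity. It is nevertheless at a finite distance, because two layers can be pulled apart at a finite cost, an observation that underlies the upper bound in \cite{BSS}. The conservation laws we use are those of \cite{Gui}, and the splitting of the potential between two directions in Section 6 is borrowed from \cite{AG}.

Section 2 shows that a minimizer has a single blowdown limit. Section 3 studies profiles of almost minimal energy and the cost of moving between them. Theorems~\ref{class} and~\ref{shape} are proved in Section 4. Section 5 gives an upper bound for the line tension, and Section 6 gives the matching lower bound and the proof of Theorem~\ref{tension}.

\section{Preliminaries and background}

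Projection onto a ball of radius at least $M$ does not increase $e$. Connections and minimizers take their values in $\overline B_M$, because $(|u|^2-M^2)_+$ is bounded and subharmonic. Hence nothing changes if we alter $W$ outside $B_{3M/2}$ while keeping \eqref{wells}, and we assume that $W(p)=K|p|^2$ for $|p|\ge 2M$. Then $D^2W$ and $D^3W$ are bounded, and $W$ is comparable to $\dist(\cdot,P)^2$. We write $\|\cdot\|$ for the norm of $L^2(\R)$.

For any map $w\in H^1_{\rm loc}$ and any direction $\xi$, the definition of $d$ gives
\begin{equation}\label{chain}
|\pt_\xi\, d(p_i,w)|\le\sqrt{2W(w)}\,|\pt_\xi w|\quad\text{a.e.}
\end{equation}

Fix $\delta_0>0$ small. If a solution satisfies $|u-p_i|\le\delta_0$ in $B_r(z)$, then the maximum principle gives
\begin{equation}\label{decay}
|u(z)-p_i|+|\nabla u(z)|\le Ce^{-cr}.
\end{equation}
In one dimension and for $i=2$ one may take $c=\mu$. Indeed $s=|u-p_2|$ satisfies $s''\ge(\mu^2-Cs)s$, and the perturbation $Cs$ is integrable by \eqref{decay}. Variation of constants then yields the limits $v_1,v_3$, together with the corresponding limits for the derivatives.

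We use the following known facts about a minimizer $u$. Every sequence $R_n\to\infty$ has a subsequence along which $u(R_n\,\cdot)$ converges in $L^1_{\rm loc}$ to a map $\chi\in BV_{\rm loc}(\R^2;P)$, called a blowdown. It minimizes
\[
E_0(\chi)=\sum_{i<j}d_{ij}\,\mathcal H^1(\pt^*S_i\cap\pt^*S_j),\qquad S_i=\chi^{-1}(p_i),
\]
under compact perturbations. The measures $R_n\,e(u)(R_nz)\,dz$ converge to the energy measure of $\chi$, and $u(R_n\,\cdot)$ converges locally uniformly in the interior of each $S_i$. These facts follow from \cite{Baldo} and the density estimate of \cite{AF}, and do not require a strict triangle inequality. See \cite[Propositions 3.1 and 4.2]{SS} and \cite[Section 2]{BSS}.

\begin{pro}\label{blow}
Assume \eqref{deg} and let $u$ be a nonconstant minimizer. After a rotation, $u(R\,\cdot)\to H_{ij}$ as $R\to\infty$, for some $i<j$. Moreover $|u-H_{ij}|+|\nabla u|\le Ce^{-c|x|}$ for $|x|\ge|y|$, and for every $y$
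\begin{equation}\label{ham}
\tfrac12\|\pt_yu(\cdot,y)\|^2=E(u(\cdot,y),\R)-d_{ij},\qquad\int_\R\pt_xu\cdot\pt_yu\,dx=0.
\end{equation}
\end{pro}

\begin{proof}
[{\bf Step 1}. Blowdowns are layered] Let $\chi$ be a blowdown. By \eqref{deg}, $E_0(\chi)$ is the total variation of $\psi=d(p_1,\chi)$. Let $\tilde\psi\in BV_{\rm loc}$ agree with $\psi$ outside a compact set. For $0<s<d_{12}<t<d_{13}$, the sets $\{\tilde\psi<s\}$ and $\{\tilde\psi>t\}$ are the first and third phases of a competitor for $\chi$. Its energy is
\[
d_{12}\operatorname{Per}\{\tilde\psi<s\}+d_{23}\operatorname{Per}\{\tilde\psi>t\}.
\]
Averaging in $s,t$ and using the coarea formula, we see that $\psi$ has least gradient. So $S_1$ and $S_3$ minimize perimeter \cite{BDG}, and each is a half-plane, the plane, or empty. They are disjoint, so $\chi$ depends on one variable and has at most two jumps.

By \eqref{decay}, $u$ cannot stay within $\delta_0$ of a well. Thus one jump line of $\chi$ passes through the origin.

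\smallskip\noindent[{\bf Step 2}. Only one type occurs] Suppose that some blowdown takes both values $p_1$ and $p_3$. Blowing down again, we find that a rotation of $H_{13}$ is a blowdown. Let $\omega(R)$ be the distance in $L^1(B_1)$ from $u(R\,\cdot)$ to the rotations of $H_{13}$, so that $\liminf\omega=0$. If a layered map is at a small distance $\eta$ from these rotations, its jump lines pass within $C\eta$ of the origin. By compactness there is therefore $K>1$ such that, for $\eta$ small and $R\ge R(\eta)$,
\[
\omega(R)\le\eta\quad\Longrightarrow\quad \omega(KR)\le\eta\ \text{ and }\ \omega\le C\eta\text{ on }[R,KR].
\]
Hence $\omega(R)\to0$.

In the remaining case every blowdown is a rotation of $H_{12}$ or $H_{23}$. The set of blowdowns is connected, so only one of the two types occurs. In all cases there are $i<j$ and unit vectors $\nu(R)$ such that $u(Rz)-H_{ij}(\nu(R)\cdot z)\to0$ in $L^1_{\rm loc}$.

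\smallskip\noindent[{\bf Step 3}. The direction converges] The tensor $\mathsf T=e(u)I-\nabla u^T\nabla u$ is divergence free. Consider a sequence of blowdowns with $\nu(R)\to(1,0)$. By \eqref{chain},
\[
e(u)\ge|\pt_x\,d(p_i,u)|+\tfrac12|\pt_yu|^2+\Big(\tfrac1{\sqrt2}|\pt_xu|-\sqrt{W(u)}\Big)^2.
\]
By lower semicontinuity the first term carries all the limiting energy, so the other two vanish in the limit. Thus $R\,\mathsf T(R\,\cdot)$ converges to $d_{ij}\,\nu^\perp\otimes\nu^\perp\,\mathcal H^1$ on the jump line.

Let $F(R)\in\R^2$ be the outward flux of $\mathsf T$ through $\pt B_R\cap\{z\cdot\nu(R)^\perp>0\}$. For $R'\in[R,2R]$ we have $\nu(R')-\nu(R)\to0$. So the divergence theorem and \eqref{decay} give $|F(R')-F(R)|\le Ce^{-cR}$, and $F$ has a limit. Averaging over $R'$ gives $F(R)=d_{ij}\,\nu(R)^\perp+o(1)$. Hence $\nu(R)$ converges, and we may assume that the limit is $(1,0)$.

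The exponential bound now follows from \eqref{decay}. The flux of $\mathsf T$ through any horizontal line equals $\lim F=(0,d_{ij})$, which is \eqref{ham}.
\end{proof}

\section{Almost minimizers in one dimension}

In this section we assume \eqref{unique} and \eqref{deg}. For $i<j$, let $\Sl_{ij}$ be the set of maps $f:\R\to\R^m$ of finite energy going from $p_i$ to $p_j$. It is an affine space over $H^1(\R)$. We call its elements \emph{slices} and set
\[
V(f)=E(f,\R)-d_{ij}\ge0.
\]

\begin{lemma}\label{compact}
Let $f_n\in\Sl_{ij}$ with $V(f_n)\to0$. Along a subsequence, one of the following holds:
\begin{itemize}
\item $\zeta_{ij}$ exists and $\|f_n-\zeta_{ij}(\cdot-x_n)\|_{H^1}\to0$ for some $x_n$;
\item $ij=13$ and $\|f_n-Z_{a_n,b_n}\|_{H^1}\to0$ with $b_n-a_n\to+\infty$.
\end{itemize}
In particular $\zeta_{12}$ and $\zeta_{23}$ exist.
\end{lemma}

\begin{proof}
A unit interval centered at a point where $\dist(f_n,P)\ge\delta_0$ carries a fixed amount of energy. So these points lie in a bounded number of clusters of bounded length, which we may assume to move infinitely far apart. Centering at each cluster, we obtain nonconstant limits $g_1,\dots,g_k$ that form a chain from $p_i$ to $p_j$, with $\sum E(g_l,\R)\le d_{ij}$.

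By the triangle inequality each $g_l$ is a translate of a connection. Since \eqref{deg} is the only equality among the triangle inequalities, either $k=1$, or $ij=13$ and the chain consists of $\zeta_{12}$ and $\zeta_{23}$. No energy is lost, so the convergence is strong in $H^1_{\rm loc}$ and the energy far from the clusters is small. There $f_n$ stays near a well, where the energy controls the $H^1$ distance to that well.
\end{proof}

Let $\Theta$ be any locally Lipschitz function on $\R^m$ with
\[
\Theta(p_1)=\Theta(p_3)=0,\qquad\Theta(p_2)=1,\qquad|\nabla\Theta|\le C_\Theta\sqrt W .
\]
The \emph{thickness} of $f\in\Sl_{13}$ is $L(f)=\int_\R\Theta(f)\,dx$. The constants below depend on $\Theta$ only through $C_\Theta$. Since $|\Theta(p)-\Theta(p_i)|\le C|p-p_i|^2$, we have
\[
L(f)=b-a+O(1)\quad\text{if }\|f-Z_{a,b}\|_{H^1}\le1\text{ and }a<b,
\]
and $L(f)=O(1)$ if $f$ is within distance $1$ of a translate of $\zeta_{13}$.

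By Lemma~\ref{compact} there are $L_1$ and $\delta_1>0$ such that no slice with $V\le\delta_1$ has $|L-L_1|\le1$. We call a slice with $V\le\delta_1$ \emph{dry} if $L<L_1$ and \emph{wet} if $L>L_1$. With $L_1$ chosen large, dry slices approach the translates of $\zeta_{13}$ as $V\to0$, and wet slices approach profiles $Z_{a,b}$ with $b-a\to\infty$. We write $\ell=b-a$ throughout.

\begin{lemma}\label{inter}
As $\ell\to\infty$, $\ E(Z_{a,b},\R)=d_{12}+d_{23}-\big(2\mu\,v_1\cdot v_3+o(1)\big)e^{-\mu\ell}$. In particular $v_1\cdot v_3\le0$, and $V(Z_{a,b})\le Ce^{-\mu\ell}$ for $\ell\ge1$.
\end{lemma}

\begin{proof}
Put $\zeta_1=\zeta_{12}(\cdot-a)$, $\zeta_3=\zeta_{23}(\cdot-b)$, $\omega_i=\zeta_i-p_2$ and $\bar x=(a+b)/2$. On $I=(-\infty,\bar x)$ we expand the energy of $Z_{a,b}=\zeta_1+\omega_3$ about $\zeta_1$. The linear term is a boundary term, because $\zeta_1$ solves the equation. Hence
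\[
E(Z_{a,b},I)=E(\zeta_1,I)+E(\zeta_3,I)+\omega_1'(\bar x)\cdot\omega_3(\bar x)+O\Big(\int_I|\omega_3|^3+|\omega_1||\omega_3|^2\Big),
\]
and the error is $O(e^{-3\mu\ell/2})$. On $(\bar x,\infty)$ the same computation gives the boundary term $-\omega_3'(\bar x)\cdot\omega_1(\bar x)$. Each of the two boundary terms equals $-(\mu\,v_1\cdot v_3+o(1))e^{-\mu\ell}$.
\end{proof}

\begin{lemma}\label{coer}
Assume \eqref{nondeg} and \eqref{generic}, and take $\delta_1$ small.
\begin{itemize}
\item[(a)] If $f\in\Sl_{13}$ is dry, or if $ij\ne13$ and $f\in\Sl_{ij}$ has $V(f)\le\delta_1$, then $\|f-\zeta_{ij}(\cdot-x_0)\|_{H^1}^2\le CV(f)$ for some $x_0$.
\item[(b)] A wet slice can be written $f=Z_{a,b}+v$, with $v$ orthogonal in $L^2$ to $\zeta_{12}'(\cdot-a)$ and $\zeta_{23}'(\cdot-b)$, and
\[
e^{-\mu\ell}+\|v\|_{H^1}^2\le CV(f).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Choose $x_0$, or $(a,b)$, to minimize the $L^2$ distance to $f$. This gives the orthogonality, and the remainder is small in $H^1$ by Lemma~\ref{compact}. The operator in \eqref{nondeg} is nonnegative and its essential spectrum is bounded away from $0$. So $E''(\zeta_{ij})$ is coercive in $H^1$ on the orthogonal complement of $\zeta_{ij}'$, and Taylor's formula gives (a).

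For (b), localize with a partition $\chi_1^2+\chi_3^2=1$ that varies on the scale $\ell$ between the two layers. This gives $E''(Z_{a,b})[v,v]\ge c\|v\|_{H^1}^2$ for large $\ell$. In the notation of the previous proof,
\[
|{-Z_{a,b}''}+\nabla W(Z_{a,b})|=|\nabla W(Z_{a,b})-\nabla W(\zeta_1)-\nabla W(\zeta_3)|\le C|\omega_1||\omega_3|,
\]
and the right-hand side has $L^2$ norm at most $C\sqrt\ell\,e^{-\mu\ell}$. Therefore
\[
V(f)\ge V(Z_{a,b})-C\ell e^{-2\mu\ell}+c\|v\|_{H^1}^2 .
\]
By Lemma~\ref{inter} and \eqref{generic}, $V(Z_{a,b})\ge ce^{-\mu\ell}$.
\end{proof}

A \emph{path} is a map $w(x,y)$ on $\R\times I$ that differs from a fixed slice by a function in $H^1(\R\times I')$, for each bounded interval $I'\subset I$. We call $y$ the time and write $w(y)=w(\cdot,y)$. The map $y\mapsto w(y)$ is continuous for the $L^2$ distance, so $V(w(y))\in[0,\infty]$ is lower semicontinuous. The \emph{action} of the path is
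\[
\A(w,I)=\int_I\fa\,dy,\qquad\fa=\tfrac12\|\pt_yw\|^2+V(w(y)).
\]
Along a path in $\Sl_{13}$ the thickness is absolutely continuous, with $|L'|\le C\sqrt{1+V}\,\|\pt_yw\|$. Hence
\begin{equation}\label{speed}
\min(1,\sqrt V)\,|L'|\le C\,\fa .
\end{equation}

Let $D(f,g)$ be the infimum of the action over paths from $f$ to $g$, of any finite duration. It is symmetric and satisfies the triangle inequality. Since $V\ge0$ has a bounded second derivative on $H^1$, we have $V(f+v)\le2V(f)+C\|v\|_{H^1}^2$. So
\begin{equation}\label{segment}
\text{the segment from $f$ to $g$, run in unit time, has action}\le C\big(V(f)+\|f-g\|_{H^1}^2\big).
\end{equation}

Translating $f$ by $s$ at the best constant speed costs at most $|s|\,\|f'\|\sqrt{2V(f)}$. In particular $D$ vanishes between translates of a connection, and we put $\Dd(f)=D(f,\zeta_{ij})$ when $\zeta_{ij}$ exists.

We \emph{open} $Z_{a,b}$ by fixing $a$ and increasing $\ell$ at speed $e^{-\mu\ell/2}$. By Lemma~\ref{inter}, opening all the way to infinity costs at most $Ce^{-\mu\ell/2}$. Opening very far, translating, and closing again gives
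\[
D(Z_{a,b},Z_{a',b'})\le Ce^{-\mu\min(\ell,\ell')/2}.
\]
Hence $\Dw(f)=\lim_{\ell\to\infty}D(f,Z_{a,b})$ is well defined and finite, and $\Dw(Z_{a,b})\le Ce^{-\mu\ell/2}$.

If $\zeta_{13}$ exists we \emph{define} $\tau_*=\Dw(\zeta_{13})$. It is positive by \eqref{speed}, since the path must cross the region $|L-L_1|\le1$, where $V>\delta_1$.

By \eqref{segment}, as $V\to0$ we have $\Dd\to0$ on dry slices and $\Dw\to0$ on wet slices. Under \eqref{nondeg} and \eqref{generic}, Lemma~\ref{coer} gives more:
\begin{equation}\label{sharp}
\begin{aligned}
&\Dd\le CV&&\text{on dry slices},\\
&e^{-\mu L}\le CV,\quad\Dw\le C\big(V+e^{-\mu L/2}\big)&&\text{on wet slices}.
\end{aligned}
\end{equation}

\begin{lemma}\label{reach}
Assume \eqref{nondeg} and \eqref{generic}, and that $\zeta_{13}$ exists. A path that starts at $\zeta_{13}$ and reaches thickness $k$ has action at least $\tau_*-Ce^{-\mu k/2}$.
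\end{lemma}

\begin{proof}
Let $\mathcal D$ be the infimum of these actions. We may assume that $k$ is large and $\mathcal D\le\tau_*$. Take a path with action at most $\mathcal D+e^{-\mu k/2}$, and stop it at the first time, say $y=0$, at which $L=k$. Let $A(y)$ be its action on $(y,0)$, and let $G=e^{-\mu L/2}\ge e^{-\mu k/2}$. We claim that
\[
A\le C(V+G)\quad\text{whenever }L\ge L_1 .
\]
This is trivial if $V>\delta_1$. Otherwise the slice is wet. By \eqref{sharp} we could continue from it to thickness $k$ at cost $C(V+G)$, and the claim follows from the near optimality of the path.

Let $y_2$ be the last time at which $V\le G$ or $L\le L_1$. On $(y_2,0)$ we have $A\le C\min(1,V)$, so \eqref{speed} gives $|L'|\le-CA'/\sqrt A$. Integrating, we get $L(y_2)\ge k-C>L_1$. Thus $V(y_2)\le G(y_2)\le Ce^{-\mu k/2}$, and the slice at $y_2$ is wet. By \eqref{sharp}, $\tau_*\le\mathcal D+Ce^{-\mu k/2}$.
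\end{proof}

\section{Proof of Theorems~\ref{class} and~\ref{shape}}

Let $u$ be a nonconstant minimizer, in the coordinates of Proposition~\ref{blow}. It is a path in $\Sl_{ij}$, and $\fa=2V$ by \eqref{ham}. The convergence of the energy of the blowdowns gives $\A(u,(-R,R))=o(R)$. We first show that $u$ minimizes the action even when the duration is free.

\begin{lemma}\label{free}
For all $y_1<y_2$, $\ \A(u,(y_1,y_2))=D(u(y_1),u(y_2))$.
\end{lemma}

\begin{proof}
Let $w$ be a path from $u(y_1)$ to $u(y_2)$ of duration $y_2-y_1+s$. Starting at time $y_1$, follow $w$, and then follow $u$ from $u(y_2)$ to $u(y_2+T)$ at speed $\lambda=T/(T-s)$. The resulting map differs from $u$ by an element of $H^1_0(\R\times(y_1,y_2+T))$. By density it is an admissible competitor. By \eqref{ham}, the change of speed multiplies the action of the last portion by $\frac12(\lambda+\lambda^{-1})=1+O(T^{-2})$. Hence $\A(u,(y_1,y_2))\le\A(w)+O(T^{-1})$, and we let $T\to\infty$.
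\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
[{\bf Step 1}. Classification] Choose $y_n^\pm\to\pm\infty$ with $V(u(y_n^\pm))\to0$. By Lemma~\ref{compact}, along a subsequence and for each sign, either $\Dd(u(y^\pm_n))\to0$ or $\Dw(u(y_n^\pm))\to0$. If the same alternative holds for both signs, then $D(u(y_n^-),u(y_n^+))\to0$. By Lemma~\ref{free} the action of $u$ vanishes, so $u$ is a translate of $\zeta_{ij}(x)$.

Otherwise $ij=13$ and $\zeta_{13}$ exists. After a reflection in $y$, the wet end is at $+\infty$, and Lemma~\ref{free} gives
\begin{equation}\label{tails}
\A(u,\R)=\tau_*,\quad\A(u,(-\infty,y))=\Dd(u(y)),\quad\A(u,(y,\infty))=\Dw(u(y)).
\end{equation}
The derivative $\pt_yu$ solves a linear elliptic system with bounded coefficients. Local estimates therefore give
\begin{equation}\label{point}
V(u(y))=\tfrac12\|\pt_yu(y)\|^2\le C\A(u,(y-1,y+1)),
\end{equation}
which tends to $0$ as $|y|\to\infty$. As $y\to+\infty$ we have $\Dd(u(y))\to\tau_*>0$, so the slices are eventually wet. Likewise they are eventually dry as $y\to-\infty$. Thus $u$ is a cusp solution. The same argument gives \eqref{tails} for every cusp solution, so $\tau_*$ is its excess energy.

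\smallskip\noindent[{\bf Step 2}. Existence] Suppose that $\zeta_{13}$ exists. Take paths $w_n$ from $\zeta_{13}$ to $Z_{a_n,b_n}$, with $b_n-a_n\to\infty$ and action tending to $\tau_*$. By projection we may assume that they are uniformly bounded. Extend them to all $y\in\R$, by $\zeta_{13}$ in the past and by opening in the future. Then $\A(w_n,\R)\to\tau_*$, and
\begin{equation}\label{almost}
\A(w_n+\varphi,\R)\ge\tau_*\quad\text{for all }\varphi\in C_c^\infty(\R^2;\R^m).
\end{equation}

Fix a small $\delta\in(0,\delta_1)$. By \eqref{speed} there is a time at which $V(w_n)\le\delta$ and $L_1\le L(w_n)\le L_1+C/\sqrt\delta$. At that time $w_n$ is wet, hence close to some $Z_{a,b}$ with $\ell$ large but bounded independently of $n$. Translate so that this time is $0$ and $a=0$.

The energy of $w_n$ is bounded on each strip $\R\times(-T,T)$. So a subsequence converges weakly in $H^1_{\rm loc}$ to a bounded map $u$. The difference $E(w_n+\varphi)-E(w_n)$ is affine in $\nabla w_n$ and passes to the limit, so \eqref{almost} shows that $u$ is a minimizer. Its trace on $\{y=0\}$ is uniformly close to a profile $Z_{0,b}$ with $b$ large, and thus comes close to all three wells. A connection stays at a positive distance from one of the wells. For $\delta$ small, Step 1 therefore shows that $u$ is a cusp solution, up to a rigid motion.
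\end{proof}

\begin{proof}[Proof of Corollary~\ref{iff}]
If the triangle inequalities are strict, all three connections exist, and \cite[Theorem 1.1]{SS} provides a minimizer whose blowdowns are triple junctions. Otherwise we relabel the wells so that \eqref{deg} holds and apply Theorem~\ref{class}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shape}]
For $y$ large, write $u(y)=Z_{a,b}+v$ as in Lemma~\ref{coer}. By the implicit function theorem $a$ and $b$ are $C^1$ in $y$. Differentiating the orthogonality relations gives
\begin{align*}
\int\pt_yu\cdot\zeta_{12}'(x-a)\,dx&=-d_{12}\,a'+O\big(\sqrt V\,(|a'|+|b'|)\big),\\
\int\pt_yu\cdot\zeta_{23}'(x-b)\,dx&=-d_{23}\,b'+O\big(\sqrt V\,(|a'|+|b'|)\big).
\end{align*}
Hence $|a'|+|b'|\le C\sqrt V$. By \eqref{ham}, the sum of the left-hand sides is $-\int\pt_yu\cdot\pt_xv=O(V)$. Since $V$ is integrable, $d_{12}a+d_{23}b$ is bounded. It remains to estimate $\ell$.

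Let $A(y)=\int_y^\infty2V$ and $G=e^{-\mu\ell/2}$. By \eqref{tails} and \eqref{sharp},
\[
A\le C(V+G),\qquad G^2\le CV .
\]
Thus $A'=-2V\le-cA^2$, so $A\le C/y$. Also $|G'|\le CG\sqrt V\le CV$, so $G\le CA\le C/y$.

For the opposite bound, note that $A'\le-cA+CG$ and $G'=o(G)$. Hence $(A/G)'\le-\frac c2A/G+C$ for large $y$, and $A\le CG$. For $0\le s\le1/G(y)$ it follows that
\[
|\ell(y+s)-\ell(y)|\le C\sqrt{sA(y)}\le C .
\]
Define $y_{k+1}=y_k+1/G(y_k)$, starting from a large $y_0$. For $k\ge1$ and $y\in[y_k,y_{k+1}]$ we get $1/G(y)\le C/G(y_{k-1})\le Cy$. So $G$ is comparable to $1/y$, that is, $\ell=\frac2\mu\log y+O(1)$. This gives the formulas for $a$ and $b$.

At the other end, \eqref{tails} and \eqref{sharp} give $\int_{-\infty}^yV\le CV(y)$. This integral therefore decays exponentially as $y\to-\infty$, and so does $V$, by \eqref{point}. As above $|x_0'|\le C\sqrt V$, and Lemma~\ref{coer}(a) concludes the proof.
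\end{proof}

\section{Upper bound for the line tension}

We now take $W_n$ as in Theorem~\ref{tension}, modified outside $B_{3M/2}$ in the same way as $W$. We write $\sigma_{ij}$ for the distances between its wells, and mark its other objects with the index $n$. We drop the index from $\e$ and $\theta$. Throughout, $n$ is large and the constants do not depend on it.

The wells of $W_n$ are within $C\e$ of those of $W$. Choose a diffeomorphism of $\R^m$ that carries the former to the latter, is a translation near each well, and is $C\e$-close to the identity in $C^3$. We compose with it, without further mention, whenever we regard a slice or a path for $W_n$ as one for $W$, or conversely. Energy densities then change by a factor $1+O(\e)$, so
\begin{equation}\label{compare}
|\sigma_{ij}-d_{ij}|+|\mu_n-\mu|\le C\e,\qquad V(\zeta_{ij}^n)\le C\e,\qquad|\fa_n-\fa|\le C\e(1+\fa).
\end{equation}
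By Lemma~\ref{compact}, $\zeta^n_{12}\to\zeta_{12}$ and $\zeta^n_{23}\to\zeta_{23}$. The estimates \eqref{decay} and \eqref{segment} hold uniformly in $n$, and the proof of Lemma~\ref{inter} gives $E_n(Z^n_{a,b},\R)\le\sigma_{12}+\sigma_{23}+Ce^{-\mu_n\ell}$.

Choose coordinates in which the positive $y$-axis bisects the second phase, with the first phase on the left. With $\beta=\theta/2$, the rays have directions
\[
t_{12}=(-\sin\beta,\cos\beta),\qquad t_{23}=(\sin\beta,\cos\beta),\qquad t_{13}=-(\sin\gamma,\cos\gamma).
\]
The balance condition reads
\[
\sigma:=\sigma_{13}\cos\gamma=(\sigma_{12}+\sigma_{23})\cos\beta,\qquad\sin\gamma=\rho\sin\beta,\qquad\rho:=\frac{\sigma_{23}-\sigma_{12}}{\sigma_{13}},
\]
and $|\rho|\le1-c$. We set
\begin{equation}\label{q}
q=(1+\rho)\sigma_{12}\sin\beta=\frac{d_{12}d_{23}}{d_{13}}\,\theta\,\big(1+O(\e+\theta^2)\big),
\end{equation}
and
\[
\mu'=\mu_n\cos\beta,\qquad\ell_*=\frac2{\mu'}\log\frac1q .
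\]
By the law of cosines, $\sigma_{12}+\sigma_{23}-\sigma_{13}$ is comparable to $q^2$.

For a slice $f$ and $i=1,2$, let
\[
Q_i(f)=\int_\R\big(d_n(p_i,H_{13})-d_n(p_i,f)\big)\,dx.
\]
From now on the thickness $L$ is the one associated with
\[
\Theta=\frac{\sigma_{12}-d_n(p_2,\cdot)+\rho\,d_n(p_1,\cdot)}{(1+\rho)\sigma_{12}} .
\]
This choice is admissible, with $C_\Theta$ independent of $n$, and it gives the identity
\begin{equation}\label{QL}
qL=\sin\beta\,Q_2-\sin\gamma\,Q_1 .
\end{equation}

\begin{lemma}\label{rough}
Every slice satisfies $E_n(f,\R)\ge\sigma_{12}+\sigma_{23}-Ce^{-\mu_nL(f)}$. In particular $L(\zeta^n_{13})\le\ell_*+C$.
\end{lemma}

\begin{proof}
We may assume that $L(f)$ is large and that $E_n(f,\R)<\sigma_{12}+\sigma_{23}$. Then $V(f)\le C\e$, so $f$ is wet, and $|f-p_2|\le\delta_0$ on an interval of length $L(f)-C$. Since $W_n$ is convex near $p_2$, the energy does not increase if we replace $f$ on this interval by the solution with the same end values that stays in this ball. By \eqref{decay}, the value $p$ of that solution at the midpoint satisfies $d_n(p_2,p)\le Ce^{-\mu_nL(f)}$. Finally,
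\[
E_n(f,\R)\ge d_n(p_1,p)+d_n(p,p_3)\ge\sigma_{12}+\sigma_{23}-2d_n(p_2,p).\qedhere
\]
\end{proof}

Every $w\in\mathcal C$ is a path. For a path $w$ we define
\[
\fb=\int_\R e_n(w)\,dx-\sigma-\sin\gamma\,\frac d{dy}Q_1(w(y)),\qquad\hat w(x,y)=w(x+y\tan\gamma,y).
\]
The slices of $w$ and $\hat w$ are translates of each other, so they have the same $V$ and $L$.

\begin{lemma}\label{formula}
For $w\in\mathcal C$,
\begin{equation}\label{tauw}
\tau(w)=\lim_{R\to\infty}\Big(\int_{-R}^R\fb\,dy-qL(w(R))\Big).
\end{equation}
For any path $w$, with $\fa_n$ evaluated on $\hat w$,
\begin{equation}\label{shear}
|\fb-\fa_n|\le Cq\,\fa_n+Cq^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z_{12}=(a,R)$, $z_{23}=(b,R)$ and $z_{13}=(x_0,-R)$ be the points where the center lines of the three asymptotic layers of $w$ leave the strip $|y|<R$. The energy of a connection has zero first moment. So cutting a layer obliquely is equivalent to cutting it orthogonally at the same point, and
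\begin{align*}
E_n(w,\{|y|<R\})&=\tau(w)+\sum\sigma_{ij}\,t_{ij}\cdot z_{ij}+o(1)\\
&=\tau(w)+2\sigma R+\sin\beta\,(\sigma_{23}b-\sigma_{12}a)-\sin\gamma\,\sigma_{13}x_0+o(1).
\end{align*}
Along a connection, the derivative of the distance to either endpoint is $\pm e_n$. Integrating by parts, we find
\[
Q_1(w(-R))=\sigma_{13}x_0+o(1),\qquad Q_2(w(R))=\sigma_{23}b-\sigma_{12}a+o(1).
\]
Together with \eqref{QL} this proves \eqref{tauw}.

For \eqref{shear}, put $t=\tan\gamma$ and $\phi=d_n(p_1,\hat w)$. A direct computation gives
\begin{align*}
\fb-\fa_n={}&(\sigma_{13}-\sigma-t\sigma_{13}\sin\gamma)+\tfrac{t^2}2\|\pt_x\hat w\|^2+(\sin\gamma-t)\int\pt_y\phi\,dx\\
&+t\int(\pt_y\phi-\pt_x\hat w\cdot\pt_y\hat w)\,dx.
\end{align*}
The first line is $O(q^2(1+\fa_n))$. By \eqref{chain},
\[
\pt_x\phi\pm\pt_y\phi\le W_n(\hat w)+\tfrac12|\pt_x\hat w\pm\pt_y\hat w|^2 .
\]
Integrating in $x$, we see that the integral in the second line is at most $\fa_n$ in absolute value.
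\end{proof}

Call a path \emph{regular} if it is Lipschitz and if $w-H_{13}$ and $\nabla w$ decay exponentially in $|x|$, uniformly in $y$.

\begin{pro}\label{upper}
Suppose that a regular path of duration $T$ and $W_n$-action $\A$ joins a translate of $\zeta_{13}^n$ to $Z^n_{a,b}$, with $\ell=b-a\ge1$. Then
\[
\tau(W_n)\le(1+Cq)\A+Cq^2T+Ce^{-\mu'\ell/2}-q\ell+Cq .
\]
\end{pro}

\begin{proof}
We construct $w\in\mathcal C$, using the given path as a piece of $\hat w$.

\smallskip\noindent[{\bf Step 1}. Opening] If $\ell<\ell_*$, we continue the path by opening $Z^n_{a,b}$ at speed $e^{-\mu'\ell/2}$ until the separation is $\ell_*$. In this range $\fa_n\le Cq^2+Ce^{-\mu'\ell}\le Ce^{-\mu'\ell}$. So the added action is at most $Ce^{-\mu'\ell/2}$, and the added time is at most $C/q$. We may therefore assume that $\ell\ge\ell_*$.

\smallskip\noindent[{\bf Step 2}. The two ends] In the past we let $w$ be the connection $\zeta^n_{13}$ laid along $t_{13}$, for which $\fb=0$. Its slices are translates of $\zeta^n_{13}(\cos\gamma\,\cdot)$. By Lemma~\ref{rough}, this profile is within $Cq^2\ell_*\le Cq$ of $\zeta_{13}^n$ in $H^1$.

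In the future, for $y\ge y_*$, we let $a'=-\tan\beta$, $b'=\tan\beta$ and $\bar x=(a+b)/2$, and we take
\[
w=p_2+\eta(x-\bar x)\big(\zeta^n_{12}((x-a)\cos\beta)-p_2\big)+\eta(\bar x-x)\big(\zeta^n_{23}((x-b)\cos\beta)-p_2\big).
\]
Here $\eta$ is smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. The first of these slices is within $Cq$ of $Z^n_{a,b}$ in $H^1$. We attach both ends by segments in $\hat w$ of unit duration. By \eqref{segment} their action is $O(q^2)$.

\smallskip\noindent[{\bf Step 3}. The energy] For $y\ge y_*$,
\[
\int e_n(w)\,dx-\sigma\le\frac{\sigma_{12}+\sigma_{23}}{\cos\beta}-\sigma+Ce^{-\mu'\ell(y)}=\sin\beta\,(\sigma_{23}b-\sigma_{12}a)'+Ce^{-\mu'\ell(y)} .
\]
Since $\ell'\ge cq$ and $\ell(y_*)\ge\ell_*$, the integral of the last term is at most $Cq$. On these slices $Q_2=\sigma_{23}b-\sigma_{12}a+O(1)$. So \eqref{QL} gives
\[
\int_{y_*}^R\fb\,dy\le qL(w(R))-q\ell(y_*)+Cq .
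\]
We bound $\fb$ on the remaining finite interval by \eqref{shear}, and conclude by \eqref{tauw}.
\end{proof}

\section{Lower bound and proof of Theorem~\ref{tension}}

The lower bound must be accurate over an unbounded range of times, so it cannot lose a fixed amount per unit time. The next proposition bounds $\fb$ from below by an exact derivative.

\begin{pro}\label{lower}
Along any path $\fb\ge0$. For every $w\in\mathcal C$ and every time $\hat y$,
\begin{equation}\label{key}
\tau(w)\ge\int_{-\infty}^{\hat y}\fb\,dy-q\max\big(L(w(\hat y)),\ell_*\big)-Cq .
\end{equation}
\end{pro}

\begin{proof}
For $0\le\vartheta\le\beta$ we split $W_n=\cos^2\vartheta\,W_n+\sin^2\vartheta\,W_n$. We pair the first part with the $x$-derivative and the second with the $y$-derivative. With $f_\vartheta(x)=w(x/\cos\vartheta,y)$, this and \eqref{chain} give
\begin{align*}
\int e_n(w)\,dx&\ge\cos\vartheta\,E_n(f_\vartheta,\R)+\sin\vartheta\int\sqrt{2W_n(w)}\,|\pt_yw|\,dx\\
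&\ge\cos\vartheta\,E_n(f_\vartheta,\R)+\sin\vartheta\max(|Q_1'|,|Q_2'|).
\end{align*}
Taking $\vartheta=|\gamma|$ and using $E_n\ge\sigma_{13}$, we get $\fb\ge0$.

Now suppose $L\ge0$ and let $0\le\lambda\le1$. By \eqref{QL},
\[
\sin\gamma\,Q_1'+\lambda qL'=\sin\beta\,\big(\lambda Q_2'+(1-\lambda)\rho\,Q_1'\big).
\]
Choose $\vartheta$ such that $\sin\vartheta=(\lambda+(1-\lambda)|\rho|)\sin\beta$. Since $|\rho|\le1-c$, we have $\cos\vartheta-\cos\beta\ge c(1-\lambda)q^2$. Also $L(f_\vartheta)=L\cos\vartheta$, so Lemma~\ref{rough} gives
\[
\fb-\lambda qL'\ge\cos\vartheta\,E_n(f_\vartheta,\R)-(\sigma_{12}+\sigma_{23})\cos\beta\ge c(1-\lambda)q^2-Ce^{-\mu'L}.
\]
Choosing $\lambda$ as a function of $L$, we obtain, for a large constant $C_0$ and almost every $y$,
\[
\fb\ge\big(q-C_0\,q^{-1}e^{-\mu'L}\big)_+\,L' .
\]
Where the bracket vanishes, this is just $\fb\ge0$. We integrate from $\hat y$ to $R$, use $q^{-1}\int_{\ell_*}^\infty e^{-\mu'k}dk\le Cq$, and apply \eqref{tauw}.
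\end{proof}

\begin{proof}[Proof of Theorem~\ref{tension}]
Below, $\fa$, $V$, dry and wet refer to $W$ and to the path $\hat w$. By \eqref{compare} and \eqref{shear},
\begin{equation}\label{ba}
\fb\ge(1-Cq-C\e)\,\fa-C(q^2+\e).
\end{equation}

\noindent[{\bf Step 1}. Proof of (i)] Let $\hat y\to-\infty$ in \eqref{key}. By Lemma~\ref{rough} we get $\tau(W_n)\ge-Cq\ell_*$, which tends to $0$. On the other hand, $\zeta^n_{13}$ is within $o(1)$ of some $Z^n_{a,b}$ with $\ell\to\infty$. Proposition~\ref{upper}, applied to the segment between them, gives $\limsup\tau(W_n)\le0$.

\smallskip\noindent[{\bf Step 2}. Upper bounds in (ii) and (iii)] Let $u$ be a cusp solution, restricted to $|y|\le T$. Join its end slices by segments of unit duration to a translate of $\zeta_{13}^n$ and to a profile $Z^n_{a,b}$. This gives a regular path. Letting $n\to\infty$ and then $T\to\infty$ in Proposition~\ref{upper}, we get $\limsup\tau(W_n)\le\tau_*$.

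In case (iii) we have $\e\le Cq^2$ and $\ell_*=\frac2\mu\log\frac1q+o(1)$. We take $T=1/q$. By the proof of Theorem~\ref{shape} and \eqref{point}, the end slices have $V\le Cq$, and $\ell(T)=\ell_*+O(1)$. By \eqref{compare} and Lemma~\ref{coer}, each $\zeta_{ij}^n$ is within $Cq$ of a translate of $\zeta_{ij}$ in $H^1$. So the segments cost $O(q)$, and the $W_n$-action of the path is at most $\tau_*+Cq+C\e T\le\tau_*+Cq$. Proposition~\ref{upper} gives
\begin{equation}\label{up3}
\tau(W_n)\le\tau_*-q\ell_*+Cq .
\end{equation}

\noindent[{\bf Step 3}. Lower bound in (ii)] Fix $\delta\in(0,\delta_1)$ and let $w\in\mathcal C$. For very negative $y$ the slices are dry, with $V\le C(\e+q^2)$. Let $\hat y$ be the first time at which $L=\ell_*$. Let $y_1$ be the last time before $\hat y$ at which the slice is dry with $V\le\delta$. Where $V>\delta$, \eqref{ba} gives $\fb\ge(1-o(1))\fa$ as $n\to\infty$.

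If $V>\delta$ on all of $(y_1,\hat y)$, then \eqref{speed} gives $\int_{y_1}^{\hat y}\fb\ge c\sqrt\delta\,(\ell_*-L_1)$, which tends to infinity. Otherwise there is a first time $y_2\in(y_1,\hat y)$ with $V\le\delta$, and the slice at $y_2$ is wet. Then
\[
\int_{y_1}^{y_2}\fb\,dy\ge(1-o(1))\big(\tau_*-\Dd(\hat w(y_1))-\Dw(\hat w(y_2))\big).
\]
The last two terms tend to $0$ with $\delta$, uniformly in $w$ and $n$. Since $\fb\ge0$ and $q\ell_*\to0$, \eqref{key} gives $\liminf\tau(W_n)\ge\tau_*$.

\smallskip\noindent[{\bf Step 4}. Lower bound in (iii)] Let $k_*=\ell_*-K$, with $K$ a constant fixed below. Let $\hat y$ be the first time at which $L=k_*$. Let $y_1$ be the last time before $\hat y$ at which the slice is dry with $V\le q$. On $(y_1,\hat y)$, either $V>q$, or the slice is wet and $V\ge ce^{-\mu L}$ by \eqref{sharp}. Since $V\le\fa$ and $\e\le Cq^2$, \eqref{ba} becomes
\[
\fb\ge\omega(L)\,\fa,\qquad\omega(k)=1-Cq-Cq^2e^{\mu k}.
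\]
We choose $K$ so that $\omega(k_*)\ge0$.

For $L_1\le k\le k_*$, let $y(k)$ be the first time after $y_1$ at which $L=k$, and let $\A_k=\A(\hat w,(y_1,y(k)))$. By \eqref{sharp} we have $\Dd(\hat w(y_1))\le Cq\le Ce^{-\mu k/2}$. So Lemma~\ref{reach} gives
\[
\A_k\ge\tau_*-Ce^{-\mu k/2}.
\]
Since $\omega$ is decreasing, on $(y_1,\hat y)$ we have
\[
\omega(L)\ge\omega(k_*)+\int_{L_1}^{k_*}|\omega'(k)|\,\mathbf 1_{\{y<y(k)\}}\,dk .
\]
We multiply by $\fa$ and integrate in $y$:
\begin{align*}
\int_{y_1}^{\hat y}\fb\,dy&\ge\omega(k_*)\A_{k_*}+\int_{L_1}^{k_*}|\omega'(k)|\,\A_k\,dk\\
&\ge\omega(L_1)\,\tau_*-Ce^{-\mu k_*/2}-Cq^2\int_{L_1}^{k_*}e^{\mu k/2}\,dk\ \ge\ \tau_*-Cq .
\end{align*}
By \eqref{key}, $\tau(W_n)\ge\tau_*-q\ell_*-Cq$. Together with \eqref{up3} and \eqref{q}, this proves (iii).
\end{proof}

\begin{rmrk}\label{example}\rm
The hypotheses of (iii) can all be met. Start from $W^0(s,t)=F(s)+Kt^2$, where $F\ge0$ is a scalar potential with nondegenerate zeros $-1,0,1$ and $2K>F''(0)$. The connections $\zeta_{12},\zeta_{23}$ lie on the axis $\{t=0\}$, and \eqref{deg}, \eqref{nondeg} and \eqref{generic} hold.

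For small $r$, let $\Gamma$ be a closed arc of the curve $\{d(p_2,\cdot)=r\}$ in $\{t>0\}$, with its ends close to the axis on either side of $p_2$. Let $0\le\eta\le1$ be smooth, equal to $1$ on $\Gamma$ and supported in a thin neighborhood of $\Gamma$. Put $W^\lambda=(1-\lambda\eta)W^0$ for $0\le\lambda<1$. Since $d(p_1,\Gamma)+r>d_{12}$ and $d(p_3,\Gamma)+r>d_{23}$, the connections $\zeta_{12},\zeta_{23}$ are unaffected. For $\lambda$ near $1$, the shortcut along $\Gamma$ makes the triangle inequality strict.

Let $\lambda_*$ be the last value for which \eqref{deg} holds. For $\lambda>\lambda_*$ the connections from $p_1$ to $p_3$ meet $\operatorname{supp}\eta$, so by Lemma~\ref{compact} a subsequence converges to a connection $\zeta_{13}$ of $W^{\lambda_*}$. Add to $W^{\lambda_*}$ a nonnegative function supported near $\Gamma$ and comparable, on $\operatorname{supp}\eta$, to the squared distance from this connection, vanishing all along it. This makes $\zeta_{13}$ unique and nondegenerate. The resulting potential $W$, with $W_n=W-\eta W^0/n$, satisfies the hypotheses of (iii).
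\end{rmrk}

\end{document}
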